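\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definit}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exc}{Exc}

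\begin{document}

\title[Soap bubbles and negative Sobolev norms]{Optimal stability for Alexandrov's Soap Bubble Theorem in negative Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For sets of finite perimeter in $\RR^N$ and every $1<p<\infty$, we prove that the $L^p$ distance of the Gauss map from that of a union of spheres is comparable, from above and from below, to the $W^{-1,p}$ deviation from constant mean curvature. For $p=1$ we obtain linear estimates for the volume, the perimeter and the Gauss map in terms of the dual Lipschitz norm of the first variation. No regularity of the boundary and no integrability of its curvature are required. We only assume a perimeter bound and that the area ratios at one fixed scale stay below $2$. In $\RR^3$ it is enough that the perimeter stays below that of two balls. As a consequence, below a dimensional threshold the isoperimetric deficit is comparable to the squared $H^{-1}$ deviation.

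We also prove a decomposition theorem for arbitrary almost critical sequences of bounded perimeter. Examples show that the constant $2$ is optimal, and that under a perimeter bound alone Alexandrov's theorem is unstable in all these norms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{State of the art and motivation}
Alexandrov's Soap Bubble Theorem \cite{Al} says that a smooth bounded domain $\Om\subset\RR^N$ whose boundary $\Ga$ has constant mean curvature $H$ is a ball. Delgadino and Maggi \cite{DM} extended it to sets of finite perimeter, where the solutions are the finite unions of disjoint equal balls. The stability problem asks how far $\Om$ is from these solutions when $H$ is close to a constant, which we normalize to be $1$.

The known answers are of three kinds. Those of the first kind allow bubbling into tangent balls, with qualitative conclusions or H\"older rates \cite{CM,DMMN,JN,Po}. Those of the second kind give sharp rates for nearly spherical or uniformly regular domains \cite{CV,KM,MP}. For instance, if $\nu$ is the outer normal, Magnanini and Poggesi \cite{MP} find a point $z$ with
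\begin{equation}\label{eq:MP}
\|\nu-(x-z)\|_{L^2(\Ga)}\le C\,\|H-1\|_{L^2(\Ga)} .
\end{equation}
Gon\c{c}alves da Silva and Poggesi \cite{GP} determine the optimal exponents for uniform closeness to a sphere in terms of $\|H-1\|_{L^r(\Ga)}$, for uniformly $C^{k,\alpha}$ domains and $r>1$, $r\ge(2N-2)/(N+1)$. Those of the third kind are sharp and need no uniform regularity. Julin, Morini, Oronzio and Spadaro \cite{JMOS} bound the isoperimetric deficit by the squared $L^2$ oscillation of $H$, for $C^2$ sets in $\RR^3$ below the perimeter of two balls; see also \cite{BZ}. Figalli and Zhang \cite{FZ} obtain such a bound in every dimension for $C^1$ sets of small excess.

All these results measure $H-1$ in a Lebesgue norm. They therefore say nothing about a general set of finite perimeter. They also cannot be reversed, since the right-hand side of \eqref{eq:MP} contains one more derivative than the left-hand side. For almost critical points of the Sobolev inequality, by contrast, the error is measured in the dual norm $H^{-1}$ \cite{Str,FG}. A trace of this norm is visible in \cite{GP}, since $(2N-2)/(N+1)$ is the critical exponent for the embedding of $L^r(\Ga)$ in $H^{-1}(\Ga)$.

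In this paper we develop the stability theory in negative Sobolev norms, for sets of finite perimeter. For graphs over a sphere with small $C^1$ norm this is a matter of linear elliptic theory. The difficulty in general is that a small negative norm gives no bound on the curvature. Thus the Heintze--Karcher inequality, the monotonicity formula and Allard's theorems cannot be applied to $\Ga$.

\subsection{Main results: optimal stability estimates with $W^{-1,p}$-type deviations}
Throughout, $N\ge3$ and $n=N-1$. We write $B$ for the unit ball of $\RR^N$, $\Sp$ for its boundary, and $\omega_n$ for the volume of the unit ball of $\RR^n$. The set $\Om\subset\RR^N$ has finite volume and finite perimeter $P(\Om)$. Its reduced boundary is $\Ga$, its outer normal is $\nu$, and $\mu=\cH^n\res\Ga$. For $X\in C^1_c(\RR^N;\RR^N)$ and $\la\in\RR$, put $D_\Ga X=DX\,(I-\nu\otimes\nu)$, $\dv_\Ga X=\tr D_\Ga X$, and
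\[
\La_{\Om,\la}(X):=\int\big(\dv_\Ga X-n\la\,X\cdot\nu\big)\,d\mu .
\]
If $\Ga$ is smooth, this equals $n\int(H-\la)X\cdot\nu\,d\mu$. For $1<p<\infty$ and $p'=p/(p-1)$, the deviations are
\begin{align*}
\de_p(\Om,\la)&:=\sup\Big\{\La_{\Om,\la}(X):\ \big\||X|+|D_\Ga X|\big\|_{L^{p'}(\Ga)}\le1\Big\},\\
\de_1(\Om,\la)&:=\sup\Big\{\La_{\Om,\la}(X):\ |X|+|DX|\le1\text{ in }\RR^N\Big\}.
\end{align*}
We omit $\la$ when $\la=1$; any other positive value is reduced to this one by a dilation. Thus $\de_p(\Om)$ is the $W^{-1,p}$ norm of $n(H-1)\nu$. It is finite for every $\Om$, and $\de_1\le P(\Om)^{1/p'}\de_p$. For smooth sets, $\de_p(\Om)\le n\|H-1\|_{L^p(\Ga)}$ for all $p\ge1$.

For a finite set $Z\subset\RR^N$, define
\[
G_Z:=\bigcup_{z\in Z}B_1(z),\qquad w_Z(x):=\min\Big\{1,\ \min_{z\in Z}|\nu(x)-(x-z)|\Big\}\quad(x\in\Ga).
\]
This is the quantity on the left of \eqref{eq:MP}, truncated at $1$. Where $w_Z<1$, it also bounds the distance of $x$ from the spheres $\partial B_1(z)$. We allow $Z=\emptyset$, with $w_Z\equiv1$, to account for sets of very small perimeter.

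We assume one of the following conditions, where $M,\rho,\eta>0$ are fixed parameters.
\begin{enumerate}[(A)]
\item $P(\Om)\le M$, and $\mu(B_\rho(x))\le(2-\eta)e^{-n\rho}\omega_n\rho^n$ for all $x\in\RR^N$.
\item $P(\Om)\le(\gamma_N-\eta)P(B)$.
\end{enumerate}
The dimensional constant $\gamma_N\in(1,2]$ is defined in Lemma \ref{lem:bubbles}, and $\gamma_3=2$. Condition (A) involves only the single radius $\rho$, so $\Ga$ may be arbitrarily irregular at smaller scales.

\begin{thm}\label{thm:main}
Let $1<p<\infty$ and let $\Om$ satisfy {\rm(A)} or {\rm(B)}. Then there is a finite set $Z$, whose points have mutual distances at least $2+1/C$, such that
\begin{equation}\label{eq:main}
C^{-1}\de_p(\Om)\le\|w_Z\|_{L^p(\Ga)}\le C\,\de_p(\Om).
\end{equation}
The constant $C$ depends only on $N$, $p$ and the parameters in {\rm(A)} or {\rm(B)}. Under {\rm(B)}, $Z$ has at most one point.
\end{thm}

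The weakest of the deviations still gives a linear estimate. Write $\|w\|_{1,\infty}:=\sup_{t>0}t\,\mu(w>t)$.

\begin{thm}[The case $p=1$]\label{thm:one}
Let $\Om$ satisfy {\rm(A)} or {\rm(B)}. Then, for some $Z$ and $C$ of the kind described in Theorem \ref{thm:main},
\begin{equation}\label{eq:one}
|\Om\Delta G_Z|+|P(\Om)-P(G_Z)|+\|w_Z\|_{1,\infty}\le C\,\de_1(\Om).
\end{equation}
\end{thm}

For $p=2$ we obtain a two-sided \L ojasiewicz inequality. Let $\Exc(\Om):=\inf_z\frac12\int\big|\nu-\frac{x-z}{|x-z|}\big|^2d\mu$.

\begin{cor}\label{cor:loj}
If $|\Om|=|B|$ and $P(\Om)^N\le(\gamma_N-\eta)P(B)^N$, then, with $C=C(N,\eta)$,
\[
C^{-1}\de_2(\Om)^2\le P(\Om)-P(B)\le\Exc(\Om)\le C\inf_{\la\in\RR}\de_2(\Om,\la)^2 .
\]
\end{cor}

\begin{rem}
\begin{enumerate}[(i)]
\item Corollary \ref{cor:loj} contains the inequality of \cite{JMOS}, with the same threshold, and the excess estimate of \cite{FZ} for $N\ge3$. It removes their regularity assumptions and replaces $L^2$ by $H^{-1}$. By the first inequality, the deviation cannot be weakened further.
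\item Theorem \ref{thm:one} contains the sharp quantitative isoperimetric inequality of \cite{FMP}. Indeed, suppose that $\mathcal D=P(\Om)/(N|B|^{1/N}|\Om|^{n/N})-1$ is small, and dilate so that $P(\Om)=N|\Om|$. Then $P(\Om)=(1+\mathcal D)^NP(B)$, so (B) holds. If $|X|+|DX|\le1$ and $|t|\le1/2$, the isoperimetric inequality for $(\mathrm{id}+tX)(\Om)$ gives $0\le C\mathcal D+t\La_\Om(X)+Ct^2$. Hence $\de_1(\Om)\le C\sqrt{\mathcal D}$.
\item Uniformly $C^{k,\alpha}$ domains of bounded diameter satisfy (A). If $\de_p$ is small, then $w_Z$ is uniformly small by H\"older continuity, so $\Ga$ is a radial graph $1+u$ with $\|u\|_{W^{1,p}}\le C\de_p$. For $1<p<n$, interpolation as in \cite{GP} yields
\[
\|u\|_{L^\infty}\le C\de_p(\Om)^\tau,\qquad\tau=\frac{k+\alpha}{k+\alpha-1+n/p}.
\]
In this class $\de_p\le C\|H-1\|_{L^r}$ when $r>1$ and $n/p=n/r-1$. This recovers the power profile of \cite{GP}, for all $1<r<n/2$.
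\end{enumerate}
\end{rem}

Without (A) or (B), several sheets of $\Ga$ may collapse onto each other. The next definition describes the resulting limits. We write $\|V\|$ for the weight of a varifold $V$ and $\de V$ for its first variation.

\begin{definit}\label{def:bubble}
A \emph{$\la$-critical pair} $(V,E)$ consists of an integral $n$-varifold $V$ in $\RR^N$ and a set $E$ of locally finite perimeter such that
\begin{equation}\label{eq:critical}
\de V(X)=n\la\int_E\dv X\,dx\qquad\text{for all }X\in C^1_c(\RR^N;\RR^N),
\end{equation}
and such that, up to $\cH^n$-null sets, the multiplicity of $V$ is odd exactly on $\partial^*E$. A \emph{weak bubble} is a $1$-critical pair with $0<\|V\|(\RR^N)<\infty$ and $|E|<\infty$.
\end{definit}

The following is an analogue of Struwe's decomposition \cite{Str}.

\begin{thm}\label{thm:decomp}
Suppose that $P(\Om_j)\le M$ and $\de_1(\Om_j)\to0$. Along a subsequence there are weak bubbles $(V^k,E^k)$, $1\le k\le K$, with $K\ge0$, and points $y_j^k$ with $|y_j^k-y_j^l|\to\infty$ for $k\ne l$, such that $\Ga_j-y_j^k\to V^k$ as varifolds and
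\[
\Big|\Om_j\,\Delta\bigcup_k(E^k+y_j^k)\Big|\to0,\qquad P(\Om_j)\to\sum_k\|V^k\|(\RR^N)=N\sum_k|E^k| .
\]
\end{thm}

Finally, a hypothesis such as (A) or (B) is necessary, and the constant $2$ is optimal.

\begin{thm}\label{thm:examples}
\begin{enumerate}[\rm(i)]
\item There are sets $\Om_j$ of bounded perimeter and diameter, with $\de_p(\Om_j)\to0$ for every $1\le p<\infty$, that converge in measure to the union of overlapping balls $B_3(e_N)\cup B_3(-e_N)$.
\item There are smooth sets $\Om_t$, whose two components converge in $C^1$ to tangent unit balls as $t\to0$, such that $\de_1(\Om_t)\le Ct^{N+1}$, while $\|w_Z\|_{1,\infty}\ge ct^N$ for every $Z$ with mutual distances at least $2$.
\end{enumerate}
\end{thm}

By (ii), Theorem \ref{thm:one} fails if $2-\eta$ is replaced by $2+\eta$ in (A) and $\rho$ is small. It also fails if $\gamma_N-\eta$ is replaced by $2+\eta$ in (B). We do not know whether $\gamma_N=2$ for $N\ge4$.

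The proofs have three ingredients. The first is an extension of Allard's compactness theorem to boundaries whose first variation is controlled only in the dual of $C^1$. It rests on a Michael--Simon inequality with an error in divergence form, and on the strong constancy argument of \cite{All86}. We prove that inequality by projecting onto hyperplanes, a method used for anisotropic varifolds in \cite{DP,FT}; related bounds on thin sets appear in \cite{DGPR}. Our test field comes from optimal transport, in the spirit of \cite{Se}. First variations in divergence form were studied under a H\"older decay assumption in \cite{BV}. For multiplicities and hidden boundaries under curvature bounds, see \cite{Sch,Be}.

The second ingredient is a level set inequality for $w_Z$, in the style of Caffarelli and Peral \cite{CP}. It takes the place of the reduction to nearly spherical sets in \cite{GP}. The third is a Calder\'on--Zygmund estimate for a radial average of $\chi_\Om$. A radial rearrangement into a $BV$ graph is also used in \cite{FZ}.

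\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools. Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:main}, \ref{thm:one} and \ref{thm:decomp} and of Corollary \ref{cor:loj}. The examples are constructed in Section \ref{sec:opt}. The Michael--Simon inequality and the compactness theorem are proved in Appendices \ref{app:MS} and \ref{app:compact}.

\section{Preliminaries}\label{sec:prelim}

Fix $p\in[1,\infty)$. By the Hahn--Banach and Riesz theorems, there is a finite measure $\beta\ge0$ such that
\begin{equation}\label{eq:beta}
|\La_{\Om,\la}(X)|\le\int(|X|+|DX|)\,d\beta\qquad\text{for all }X\in C_c^1(\RR^N;\RR^N),
\end{equation}
where
\begin{equation}\label{eq:betasize}
\beta(\RR^N)\le\de_1(\Om,\la)\ \text{ if }p=1,\qquad\beta=h\mu\ \text{ with }\|h\|_{L^p(\Ga)}\le\de_p(\Om,\la)\ \text{ if }p>1.
\end{equation}
For $0<r\le1$, the set $(\Om-x)/r$ satisfies \eqref{eq:beta} with the constant $r\la$ and the measure $S\mapsto r^{-n}\beta(x+rS)$.

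We use the standard theory of sets of finite perimeter and of varifolds \cite{AFP,All72,Si}, and in particular the following facts.
\begin{enumerate}
\item[(F1)] For a $\la$-critical pair, the mean curvature vector of $V$ is bounded by $n|\la|$. Hence the ratio $e^{n|\la|r}\|V\|(B_r(x))/(\omega_nr^n)$ is nondecreasing in $r$ \cite[\S17]{Si}. Its limit as $r\to0$, the density, is at least $1$ on the support. In particular, finite mass implies compact support.
\item[(F2)] There is $\ve_N\in(0,1)$ such that every nonzero stationary integral $n$-varifold in $\RR^N$ with $\|V\|(B_R)\le(1+\ve_N)\omega_nR^n$ for all large $R$ is a hyperplane of multiplicity one. This is Allard's regularity theorem \cite[\S24]{Si}, applied with $R\to\infty$.
\item[(F3)] A set $E$ of finite volume and perimeter with $\La_E=0$ is a finite union of disjoint open unit balls, up to a null set \cite{DM}.
\item[(F4)] On almost every line parallel to a given direction, $\chi_\Om$ agrees a.e.\ with a function whose jumps are locally finite and occur exactly at the points of $\Ga$. The line exits or enters $\Om$ according to the sign of the component of $\nu$ along it \cite[\S3.11]{AFP}. In polar coordinates, the same holds for almost every open ray from a given point.
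\end{enumerate}

The next two results are proved in the appendices. Note that the last term of \eqref{eq:MS} contains no derivative of $\zeta$.

\begin{lem}\label{lem:MS}
Assume \eqref{eq:beta} with $|\la|\le\la_0$. If $U$ is open and $0\le\zeta\in C_c^1(U)$, then, with $C=C(N,\la_0)$,
\begin{equation}\label{eq:MS}
\int\zeta\,d\mu\le C\mu(U)^{1/n}\int(\zeta+|\na\zeta|)\,d(\mu+\beta)+C\int\zeta\,d\beta .
\end{equation}
\end{lem}

\begin{prop}\label{prop:compact}
Let $(\Om_j,\la_j,\beta_j)$ satisfy \eqref{eq:beta}, with $\la_j\to\la$. Suppose that $\sup_j\mu_j(B_R)<\infty$ and $\beta_j(B_R)\to0$ for every $R$. Then there is a $\la$-critical pair $(V,E)$ such that, along a subsequence, $\Ga_j\to V$ as varifolds and $\Om_j\to E$ locally in measure.
\end{prop}

\begin{lem}\label{lem:bubbles}
Let $(V,E)$ be a weak bubble. Then $E$ and the support of $V$ are bounded, and
\begin{equation}\label{eq:mass}
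\|V\|(\RR^N)=N|E|\ge P(B).
\end{equation}
If the density of $V$ is everywhere less than $2$, then $E$ is a union of unit balls with disjoint closures and $\|V\|=\cH^n\res\partial^*E$.

Let $\gamma_N$ be the infimum of $\|V\|(\RR^N)/P(B)$ over all weak bubbles that have a point of density at least $2$. Then $1<\gamma_N\le2$ and $\gamma_3=2$.
\end{lem}

\begin{proof}
The support is compact by (F1), and then $E$ is bounded because $|E|<\infty$. Testing \eqref{eq:critical} with $X=x$ gives the equality in \eqref{eq:mass}. By the isoperimetric inequality,
\[
N|B|^{1/N}|E|^{n/N}\le P(E)\le\|V\|(\RR^N)=N|E| .
\]
So $|E|\ge|B|$, with equality only if $V$ is a unit sphere of multiplicity one. This argument uses only integrality, \eqref{eq:critical} and the inequality $\cH^n\res\partial^*E\le\|V\|$.

If the density is less than $2$, the multiplicity is $1$ almost everywhere, and parity gives $\|V\|=\cH^n\res\partial^*E$. Then (F3) applies, and the balls cannot touch.

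Two tangent balls show that $\gamma_N\le2$. Suppose that $\gamma_N=1$, and take a minimizing sequence with density at least $2$ at the origin. By Allard's compactness theorem, a subsequence converges to a pair with the three properties just listed and with mass at most $P(B)$. By (F1), its density at the origin is at least $2$. This contradicts the equality case above. For $N=3$, the Li--Yau inequality for varifolds \cite[Appendix A]{KS} bounds the density by $\frac1{16\pi}\int|\vec H|^2d\|V\|\le\|V\|(\RR^3)/(4\pi)$. Hence $\gamma_3=2$.
\end{proof}

For $u\in BV(\Sp)$, we denote by $\na u$ the density of the absolutely continuous part of $Du$.

\begin{lem}\label{lem:CZ}
Let $u\in BV(\Sp)$ be orthogonal to the coordinate functions. Suppose that, for a function $k\ge0$ and a measure $\fm\ge0$,
\[
\Big|\int_\Sp u\,(\Delta\vp+n\vp)\Big|\le\int_\Sp(|\vp|+|\na\vp|)\,(k\,d\cH^n+d\fm)\qquad\text{for all }\vp\in C^\infty(\Sp).
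\]
Then $v=\min\{1,|u|+|\na u|\}$ satisfies, for $1<p<\infty$,
\[
\|u\|_{L^1}+\sup_{t>0}t\,\cH^n(v>t)\le C_N\big(\|k\|_{L^1}+\fm(\Sp)\big),\qquad\int_\Sp v^p\le C_{N,p}\big(\|k\|_{L^p}^p+\fm(\Sp)\big).
\]
\end{lem}

\begin{proof}
By Hahn--Banach, $\Delta u+nu=f+\dv F$, where $(f,F)=\Xi_1+\Xi_2$, $|\Xi_1|\le2k\,\cH^n$ and $|\Xi_2|\le2\fm$. Suppose first that $\Xi_1$ and $\Xi_2$ are smooth. The kernel of $\Delta+n$ is spanned by the coordinate functions, and its inverse on their orthogonal complement is a pseudodifferential operator of order $-2$. So the map $(f,F)\mapsto u$ has order $-1$ and is bounded on $L^1$. The map $T:(f,F)\mapsto(u,\na u)$ has order $0$, so it is bounded on $L^p$ and of weak type $(1,1)$ \cite[Chapter VI]{St}. This gives the first estimate. The second follows from $\|T\Xi_1\|_{L^p}\le C\|k\|_{L^p}$ and
\[
\int_\Sp\min\{1,|T\Xi_2|\}^p\le C\,\fm(\Sp)\int_0^1pt^{p-2}\,dt .
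\]
In general, average $u$, $\Xi_1$ and $\Xi_2$ over rotations, against a smooth approximate identity on $SO(N)$. This preserves the equation and the orthogonality, and does not increase the norms of the data. The averages of $u$ and $Du$ converge in measure to $u$ and $\na u$, by the differentiation theorem for measures. Fatou's lemma concludes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:one} and \ref{thm:decomp}}\label{sec:proofs}

For $0<d\le1/10$, we call $Z$ \emph{$d$-separated} if its points have mutual distances at least $2+4d$. We write $w=w_Z$. The shells
\[
A_z:=\big\{x:\ \big||x-z|-1\big|<2d\big\},\qquad z\in Z,
\]
are then disjoint. If $w(x)\le d$, then $x$ lies in exactly one shell $A_z$, and
\begin{equation}\label{eq:near}
w(x)=|\nu-(x-z)|,\qquad\big||x-z|-1\big|\le w(x),\qquad\Big|\nu-\frac{x-z}{|x-z|}\Big|\le2w(x).
\end{equation}

We need three lemmas. The first is the easy half of \eqref{eq:main}.

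\begin{lem}\label{lem:lower}
If $Z$ is $d$-separated and $1<p<\infty$, then $\de_p(\Om)\le C(N,d)\|w\|_{L^p(\Ga)}$ for every $\Om$.
\end{lem}

\begin{proof}
For smooth fields $X,Y$, the expression
\[
\dv(Y\dv X-DX\,Y)=\dv X\dv Y-\tr(DX\,DY)
\]
is symmetric in $X$ and $Y$. By the divergence theorem and approximation, $\int Q(X,Y)\,d\mu=\int Q(Y,X)\,d\mu$ for $X,Y\in C_c^1$, where
\[
Q(X,Y):=(Y\dv X-DX\,Y)\cdot\nu=(Y\cdot\nu)\dv_\Ga X-\nu\cdot(D_\Ga X)Y .
\]
Choose $Y$ equal to $x-z$ on $\overline B_{1+d}(z)$ for each $z\in Z$, with $|Y|+|DY|\le C$. Then
\[
\La_\Om(X)=\int\big[\dv_\Ga X-Q(X,Y)\big]\,d\mu+\int\big[Q(Y,X)-nX\cdot\nu\big]\,d\mu .
\]
Where $w\le d$ we have $|Y-\nu|=w$ and $DY=I$. There the first bracket is bounded by $Cw|D_\Ga X|$ and the second vanishes. Where $w>d$, both are bounded by $Cw(|X|+|D_\Ga X|)$. Now apply H\"older's inequality.
\end{proof}

The second lemma controls the part of $\Ga$ where $w$ is not small, including folds, tentacles and small components.

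\begin{lem}\label{lem:level}
There is $\si_0=\si_0(N,d)>0$ with the following property. Let $0<\si\le\si_0$, $\kappa>0$ and $1\le p<\infty$. There are $\ve,C>0$, depending only on $N,d,p,\si,\kappa$, such that if $Z$ is $d$-separated and $\mu(w>\si)\le\ve$, then
\[
\mu(w>2\si)\le\kappa\,\mu(w>\si)+C\de_p(\Om)^p .
\]
\end{lem}

\begin{proof}
Take $\si_0<\min\{d,\omega_n\}$, and put $F=\{x\in\Ga:w(x)>\si\}$.

\emph{Step 1: a stopping radius.} For $\mu$-a.e.\ $x\in F$ we have $r^{-n}\mu(F\cap\overline B_r(x))\to\omega_n$ as $r\to0$. So there is $r=r(x)\in(0,(\ve/\si)^{1/n}]$ with
\begin{equation}\label{eq:stop}
\mu(F\cap\overline B_r(x))\ge\si r^n,\qquad\mu(F\cap\overline B_R(x))<\si R^n\quad\text{for all }R>r.
\end{equation}
Since $\si<d$, all points of $(\Ga\setminus F)\cap B_\si(x)$, if there are any, lie in the same shell $A_z$. With $a=x-z$ we get
\begin{equation}\label{eq:a}
|\nu-a|\le\si+R\quad\text{on }(\Ga\setminus F)\cap B_R(x),\qquad R\le\si .
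\end{equation}
These normals are therefore within $4\si$ of one unit vector $e$. The divergence theorem in $\Om\cap B_R(x)$ gives $\int_{B_R(x)}\nu\cdot e\,d\mu\le\omega_nR^n$. Hence $(1-4\si)\mu(B_R(x)\setminus F)\le(\omega_n+\si)R^n$ for $r<R\le\si$. If $\si_0$ is small, it follows that
\begin{equation}\label{eq:ratio}
\mu(B_R(x))\le(1+\ve_N)\omega_nR^n\qquad\text{for }r<R\le\si .
\end{equation}

\emph{Step 2: blow-up.} Let $\beta$ be as in \eqref{eq:beta}--\eqref{eq:betasize}. We claim that there is $L=L(N,d,\si,\kappa)>5$ such that, for $x$ and $r$ as in Step 1,
\begin{equation}\label{eq:claim}
Lr\le\si\ \text{ and }\ \beta(B_{Lr}(x))\le r^n/L\quad\Longrightarrow\quad\mu\big(\{w>2\si\}\cap\overline B_{5r}(x)\big)\le\kappa\si r^n .
\end{equation}
Otherwise there are counterexamples $\Om_j,Z_j,x_j,r_j$ with $L=j$. Rescale by $y\mapsto(y-x_j)/r_j$, and denote the rescaled objects by $\mu_j,\nu_j,\beta_j,F_j,w_j$. Then $\la_j=r_j\to0$ and $\beta_j(B_j)\le1/j$. By \eqref{eq:ratio} and Proposition \ref{prop:compact}, a subsequence converges to a $0$-critical pair $(V,E)$. By \eqref{eq:stop}, $\|V\|(\overline B_1)\ge\si$. So (F2) shows that $V$ is a hyperplane of multiplicity one.

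By parity, $E$ is a half-space bounded by this hyperplane. Let $\nu_\infty$ be its outer normal. Since $\mu_j\rightharpoonup\|V\|$ and $\nu_j\mu_j\rightharpoonup\nu_\infty\|V\|$, we have
\begin{equation}\label{eq:strong}
\int_{B_R}|\nu_j-\nu_\infty|^2\,d\mu_j\to0\qquad\text{for every }R .
\end{equation}
Fix $R>1$ with $\|V\|(B_R)>\si R^n$. By \eqref{eq:stop}, $\liminf\mu_j(B_R\setminus F_j)>0$. In particular the vector $a_j$ of \eqref{eq:a} is defined for large $j$, and $|\nu_j-a_j|\le\si+Rr_j$ on $B_R\setminus F_j$. With \eqref{eq:strong}, this gives $\limsup|\nu_\infty-a_j|\le\si$. On $\overline B_5$,
\[
w_j\le|\nu_j-\nu_\infty|+|\nu_\infty-a_j|+5r_j .
\]
Thus $\mu_j(\{w_j>2\si\}\cap\overline B_5)\to0$. This contradiction proves \eqref{eq:claim}.

\emph{Step 3: covering.} Choose $\ve$ so that $L(\ve/\si)^{1/n}\le\si$. Let $F'$ be the set of points $x$ of Step 1 with $\beta(B_{Lr}(x))\le r^n/L$, and let $F''$ be the set of the remaining ones.

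By Vitali's covering lemma, there are disjoint balls $\overline B_{r_i}(x_i)$, with $x_i\in F'$ and $r_i=r(x_i)$, whose fivefold enlargements cover $F'$. By \eqref{eq:claim} and \eqref{eq:stop},
\[
\mu(\{w>2\si\}\cap F')\le\kappa\sum_i\si r_i^n\le\kappa\,\mu(F).
\]
Likewise, there are disjoint balls $B^i=B_{Lr_i}(x_i)$, with $x_i\in F''$, whose fivefold enlargements cover $F''$. By \eqref{eq:stop}, $\mu(F'')\le\si(5L)^n\sum_ir_i^n$. Here $r_i^n\le L\beta(B^i)$. If $p>1$, H\"older's inequality and \eqref{eq:ratio} turn this into $r_i^n\le C\int_{B^i}h^p\,d\mu$. In both cases \eqref{eq:betasize} gives $\mu(F'')\le C\de_p(\Om)^p$.
\end{proof}

The third lemma is the linearized estimate. Fix a smooth $\zeta:\RR\to[0,1]$, supported in $(1-2d,1+2d)$ and equal to $1$ on $[1-d,1+d]$. For $z\in\RR^N$ and $\xi\in\Sp$, put
\[
u_z(\xi):=\int_0^\infty\zeta(r)\big(\chi_\Om(z+r\xi)-\chi_B(r\xi)\big)\,dr .
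\]
We call $Z$ \emph{centered} if $\int_\Sp u_z(\xi)\,\xi\,d\xi=0$ for all $z\in Z$.

\begin{lem}\label{lem:linear}
Let $Z$ be $d$-separated and centered, and let $|\Om\Delta G_Z|$ be sufficiently small in terms of $N$ and $d$. Then, for $1<p<\infty$,
\begin{gather}
\int w^p\,d\mu\le C_0\Big(\de_p(\Om)^p+\int w^{2p}\,d\mu\Big),\label{eq:linp}\\
|\Om\Delta G_Z|+|P(\Om)-P(G_Z)|+\|w\|_{1,\infty}\le C_0\Big(\de_1(\Om)+\int w^2\,d\mu\Big).\label{eq:lin1}
\end{gather}
The constant $C_0$ depends only on $N$, $d$, $\#Z$ and, in \eqref{eq:linp}, on $p$.
\end{lem}

\begin{proof}
Let $b=\mu(w>d)$. By Chebyshev's inequality, errors of size $Cb$ are admissible in both estimates. Fix $z\in Z$ and translate so that $z=0$. Write $A=A_0$, $u=u_0$, $r=|x|$ and $\xi=\pi(x)=x/|x|$.

\emph{Step 1: the graphical part.} We have $w>d$ on $\Ga\cap B_{1-d}$ and on $\Ga\cap A^+$, where $A^+=\{1+d<r<1+2d\}$. Since $|\Om\Delta G_Z|$ is small, the relative isoperimetric inequality gives
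\begin{equation}\label{eq:reliso}
|B_{1-d}\setminus\Om|+|A^+\cap\Om|\le Cb .
\end{equation}
Let $I_\xi=\{r\xi:|r-1|<2d\}$. Let $\Sp'$ be the set of directions for which (F4) holds and $I_\xi\cap\Ga$ is a single point $x(\xi)$, with $w(x(\xi))\le d$. Let $\Ga'=\{x(\xi):\xi\in\Sp'\}$. We claim that
\begin{equation}\label{eq:bad}
\cH^n(\Sp\setminus\Sp')+\mu(A\setminus\Ga')\le Cb .
\end{equation}
By \eqref{eq:near}, every point of $\Ga\cap A$ with $w\le d$ has $\nu\cdot\xi\ge1/2$, so the ray exits $\Om$ there. Exits and entries alternate. Hence, for a.e.\ $\xi\notin\Sp'$, either $I_\xi$ meets $\{w>d\}$, or $\chi_\Om$ is a.e.\ constant on $I_\xi$. The first set of directions has measure at most $Cb$, since $\pi$ is Lipschitz on $A$. So does the second, by \eqref{eq:reliso}.

Next, the number of exits on $I_\xi$ is at most $1+\#(I_\xi\cap\{w>d\})$. The Jacobian of $\pi$ on $\Ga$ is $|\nu\cdot\xi|r^{-n}$. The area formula thus gives $\mu(\{w\le d\}\cap A\setminus\Ga')\le C\cH^n(\Sp\setminus\Sp')+Cb$. This proves \eqref{eq:bad}.

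For a smooth tangent field $T$ on $\Sp$, the divergence theorem applied to $\zeta(r)r^{1-n}T(\xi)$ gives
\begin{equation}\label{eq:Du}
\int_\Sp u\,\dv_\Sp T=\int\zeta\,r^{1-n}\,T\cdot\nu\,d\mu .
\end{equation}
So $u\in BV(\Sp)$ and $Du=-\pi_\#(\zeta r^{1-n}\nu^\top\mu)$, where $\nu^\top=\nu-(\nu\cdot\xi)\xi$. Also $|u|\le1$. For a.e.\ $\xi\in\Sp'$, evaluating at $x(\xi)$, we find
\begin{equation}\label{eq:graph}
u=r-1,\qquad\na u=-\frac{r\,\nu^\top}{\nu\cdot\xi},\qquad\text{and hence}\quad w\le C\min\{1,|u|+|\na u|\}.
\end{equation}
On $\Ga'$ we have $d\mu=r^n(\nu\cdot\xi)^{-1}d\xi$. This density lies between two positive constants and equals $1+O(|u|+w^2)$.

\emph{Step 2: the equation for $u$.} For $\vp\in C^\infty(\Sp)$, take $X=\zeta(r)\vp(\xi)\xi$, and put $\Phi=|\vp|+|\na\vp|$. Then $|X|+|DX|\le C\Phi(\xi)\chi_A$. On $\Ga'$ we have $\zeta=1$, $\zeta'=0$, $|r-1|\le w$, $|\nu^\top|\le2w$ and $1-\nu\cdot\xi\le2w^2$. Therefore, on $\Ga'$,
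\begin{align*}
\dv_\Ga X-nX\cdot\nu&=\frac{n-|\nu^\top|^2}{r}\,\vp-\frac{\nu\cdot\xi}{r}\,\nu\cdot\na\vp-n\vp\,\nu\cdot\xi\\
&=-n(r-1)\vp-r^{1-n}\,\nu\cdot\na\vp+O(w^2\Phi).
\end{align*}
Integrate this, and use \eqref{eq:beta}, \eqref{eq:graph}, and \eqref{eq:Du} with $T=\na\vp$. The result is
\begin{equation}\label{eq:equ}
\Big|\int_\Sp u\,(\Delta\vp+n\vp)\Big|\le C\Big(\int_A\Phi\,d\beta+\int_{\Ga'}w^2\Phi\,d\mu+\int_{A\setminus\Ga'}\Phi\,d\mu+\int_{\Sp\setminus\Sp'}\Phi\,d\xi\Big).
\end{equation}

\emph{Step 3: proof of \eqref{eq:linp}.} Here $\beta=h\mu$. By \eqref{eq:equ}, Lemma \ref{lem:CZ} applies with $k(\xi)=C(h+w^2)(x(\xi))$ on $\Sp'$, $k=0$ elsewhere, and a measure $\fm$ such that
\[
\fm(\Sp)\le C\int_{A\setminus\Ga'}(1+h)\,d\mu+C\cH^n(\Sp\setminus\Sp')\le C(b+\de_p^p).
\]
We used $h\le1+h^p$ and \eqref{eq:bad}. By \eqref{eq:graph}, $\int_{\Ga'}w^p\,d\mu$ is bounded by the right-hand side of \eqref{eq:linp}. Sum over $z\in Z$. The rest of $\Ga$ has measure at most $Cb$, by \eqref{eq:bad} and because $w>d$ outside the shells. This proves \eqref{eq:linp}.

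\emph{Step 4: proof of \eqref{eq:lin1}.} Let $\mathcal E=\de_1(\Om)+\int w^2d\mu$. Now \eqref{eq:equ} allows us to apply Lemma \ref{lem:CZ} with $k=0$ and $\fm(\Sp)\le C\mathcal E$. As in Step 3, this gives $\|u\|_{L^1}+\|w\|_{1,\infty}\le C\mathcal E$. By Step 1,
\[
|\mu(A)-P(B)|+|(\Om\Delta B)\cap B_{1+2d}|\le C\Big(\|u\|_{L^1}+\int w^2d\mu+b\Big)\le C\mathcal E .
\]
The perimeter outside the shells is at most $b$. Finally, let $\psi$ be a cutoff vanishing on all the balls $B_{1+d}(z)$ and equal to $1$ outside all the balls $B_{1+2d}(z)$. The Sobolev inequality for $\psi\chi_\Om$ and \eqref{eq:reliso} give $|\Om\setminus\bigcup_zB_{1+2d}(z)|^{n/N}\le Cb$. This volume is at most $1$, so it is at most $Cb$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
Choose the sequences $y_j^1,y_j^2,\dots$ one after another, passing to subsequences. At each step we require that $\liminf_j\mu_j(B_1(y_j^k))>0$ and that $y_j^k$ diverges from the earlier sequences. Proposition \ref{prop:compact}, applied to $\Om_j-y_j^k$, gives a weak bubble $(V^k,E^k)$. By \eqref{eq:mass}, the process stops after $K\le M/P(B)$ steps.

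Choose $R$ such that $B_R$ contains every $E^k$ and the support of every $V^k$. Put $O_j(t)=\RR^N\setminus\bigcup_kB_{R+t}(y_j^k)$. Since the process has stopped,
\[
s_j:=\sup\{\mu_j(B_1(y)):y\in O_j(1)\}\to0 .
\]
Take a partition of unity with uniformly bounded gradients, subordinate to a cover of $\RR^N$ by unit balls of bounded overlap. Sum \eqref{eq:MS} over the balls that meet $O_j(2)$. This gives
\[
\mu_j(O_j(2))\le Cs_j^{1/n}\big(M+\de_1(\Om_j)\big)+C\de_1(\Om_j)\to0 .
\]
By local convergence, $|\Om_j\cap O_j(2)\setminus O_j(3)|\to0$. The Sobolev inequality with a cutoff then gives $|\Om_j\cap O_j(3)|\to0$. So neither perimeter nor volume is left outside the balls $B_{R+3}(y_j^k)$. The theorem follows from the local convergence and \eqref{eq:mass}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:one}]
Fix $p\in[1,\infty)$ and the parameters in (A) or (B). Suppose that for each $j$ the conclusion fails with $C=j$ for some admissible $\Om_j$. In particular it fails for $Z=\emptyset$. Perimeters and volumes are bounded, so in view of Lemma \ref{lem:lower} this forces $\de_p(\Om_j)\to0$. Hence $\de_1(\Om_j)\to0$, and Theorem \ref{thm:decomp} applies.

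Each $V^k$ has density less than $2$ everywhere. Under (A) this follows from (F1) at the radius $\rho$, and under (B) from the definition of $\gamma_N$. By Lemma \ref{lem:bubbles}, each $E^k$ is a union of unit balls with disjoint closures, and $V^k$ is its boundary with multiplicity one. So there are $d\in(0,1/20]$ and $2d$-separated sets $Z_j$, of fixed cardinality, such that
\begin{equation}\label{eq:qual}
|\Om_j\Delta G_{Z_j}|\to0,\qquad\int w_{Z_j}\,d\mu_j\to0 .
\end{equation}
For the second limit, expand $|\nu_j-(x-z)|^2$ near each sphere and use the weak convergence of $\mu_j$ and of $\nu_j\mu_j$. The remaining area tends to zero. Under (B) we have $\#Z_j\le1$, because $\gamma_N\le2$.

We next center $Z_j$. Let $\Psi(r)=\int_r^\infty\zeta(s)s^{-n}ds$ and $z\in Z_j$. On $\overline B_d(z)$, the smooth function $y\mapsto\int_{\Om_j}\Psi(|x-y|)\,dx$ differs by $o(1)$, uniformly, from $y\mapsto\int_{B_1(z)}\Psi(|x-y|)\,dx$. The latter attains its maximum only at $z$, since $\Psi(r)>\Psi(1)>\Psi(r')$ for $r<1<r'$. So the former has a critical point $z'$ with $|z'-z|=o(1)$. The vanishing of its gradient says that $\int_\Sp u_{z'}(\xi)\,\xi\,d\xi=0$. Replace each $z$ by $z'$. Then $Z_j$ is $d$-separated and centered, and \eqref{eq:qual} still holds.

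For large $j$, Lemma \ref{lem:linear} applies with $C_0$ independent of $j$. By \eqref{eq:qual}, so does Lemma \ref{lem:level}, for any fixed $\si\le\si_0$ and $\kappa>0$. We drop the index $j$. If $p>1$, then
\[
\int w^{2p}d\mu\le(2\si)^p\int w^pd\mu+\mu(w>2\si)\le\big((2\si)^p+\kappa\si^{-p}\big)\int w^pd\mu+C\de_p^p .
\]
If $p=1$, then
\[
\int w^2d\mu=\int_0^12t\,\mu(w>t)\,dt\le4\si\|w\|_{1,\infty}+\mu(w>2\si)\le\big(4\si+\kappa\si^{-1}\big)\|w\|_{1,\infty}+C\de_1 .
\]
Choose first $\si$ and then $\kappa$ so that the factor in parentheses is at most $1/(2C_0)$. Absorbing this term in \eqref{eq:linp} or \eqref{eq:lin1} gives the upper bound in \eqref{eq:main}, or \eqref{eq:one}, with a constant independent of $j$. Lemma \ref{lem:lower} gives the lower bound in \eqref{eq:main}. This contradicts the choice of $\Om_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loj}]
Let $\mathcal D=P(\Om)-P(B)$. For any choice of the origin, the divergence theorem and $|\Om|=|B|$ give
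\begin{equation}\label{eq:exc}
\frac12\int|\nu-\xi|^2d\mu=P(\Om)-\int_\Om\frac nr\,dx=\mathcal D+n\int_{\Om\Delta B}\Big|1-\frac1r\Big|\,dx .
\end{equation}
This proves the middle inequality.

Fusco and Julin \cite{FJ} proved that $\Exc(\Om)\le C(N)\mathcal D$, with the infimum attained. So we can choose the origin such that \eqref{eq:exc} is at most $C\mathcal D$. Let $\phi(r)=\min\{1,(r-1)^2\}$. Since $\phi(1)=0$ and $|\dv(\phi\xi)|\le C|1-1/r|$,
\[
\int\phi\,d\mu\le\int(1-\nu\cdot\xi)\,d\mu+\int(\chi_\Om-\chi_B)\dv(\phi\xi)\,dx\le C\mathcal D .
\]
As $w_{\{0\}}^2\le2|\nu-\xi|^2+2\phi$, Lemma \ref{lem:lower} gives the first inequality.

If the last inequality fails, there are admissible $\Om_j$ and $\la_j$ with $\Exc(\Om_j)>j\,\de_2(\Om_j,\la_j)^2$. Since $\Exc\le2P$, we get $\de_2(\Om_j,\la_j)\to0$. By the relative isoperimetric inequality, some unit cube contains a definite fraction of the volume of $\Om_j$. After translations and along a subsequence, $\Om_j\to E$ locally, with $0<|E|\le|B|$. Testing with a fixed $X$ such that $\int_E\dv X\ne0$ shows that $\la_j$ is bounded. We may assume that $\la_j\to\la$. Proposition \ref{prop:compact} gives a $\la$-critical pair $(V,E)$ of finite nonzero mass. By (F1) we may test with $X=x$, so $\|V\|(\RR^N)=N\la|E|$ and $\la>0$.

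The sets $\widetilde\Om_j=\la_j\Om_j$ satisfy $\de_2(\widetilde\Om_j)\le C\de_2(\Om_j,\la_j)$. By Theorem \ref{thm:decomp}, $P(\widetilde\Om_j)-N|\widetilde\Om_j|\to0$ along a subsequence, that is, $P(\Om_j)/P(B)\to\la$. Therefore
\[
P(\widetilde\Om_j)\to\la^NP(B)\le(\gamma_N-\eta)P(B).
\]
So Theorem \ref{thm:main} applies to $\widetilde\Om_j$ under (B), with $\eta/2$. For large $j$ the set $Z$ is not empty, so it is a single point. Hence $\Exc(\widetilde\Om_j)\le2\|w_Z\|_{L^2}^2\le C\de_2(\Om_j,\la_j)^2$, a contradiction.
\end{proof}

\section{Optimality of the assumptions: proof of Theorem \ref{thm:examples}}\label{sec:opt}

The rate in Theorem \ref{thm:main} is optimal because the estimate is two-sided. The rate in Theorem \ref{thm:one} is attained by the balls $B_{1+t}$. We turn to the hypotheses.

\begin{proof}[Proof of Theorem \ref{thm:examples} (i)]
Let $E=B_3(e_N)\cup B_3(-e_N)$. Its boundary consists of two spherical caps $\Sigma_\pm$. They meet along the rim $S$ of the disc $\Sigma_0=\{x_N=0,\ |x|\le\sqrt8\}$. If $e$ is the radial unit vector along $S$, the outer conormals of $\Sigma_\pm$ and $\Sigma_0$ are $-(e\pm\sqrt8\,e_N)/3$ and $e$. With the weights $3,3,2$ they add up to zero. The caps have mean curvature $1/3$, and so
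\begin{equation}\label{eq:balance}
3\int_{\Sigma_+}\dv_{\Sigma_+}X+3\int_{\Sigma_-}\dv_{\Sigma_-}X+2\int_{\Sigma_0}\dv_{\Sigma_0}X=n\int_{\partial E}X\cdot\nu .
\end{equation}
This is a weak bubble. We realize its multiplicities by sheets that are pinched together along a fine grid.

Let $K_j=S\cup\{x:jx_1\in\mathbb Z\}$ and $g_j=j^{-1}\dist(\cdot,K_j)$. Let $\nu$ be the outer normal on the caps, and let $\nu=e_N$ on $\Sigma_0$. On each of the three faces $\Sigma$, consider the sheets parametrized by
\[
f_i(y)=y+i\,g_j(y)\nu(y),\qquad i=0,1,2\text{ on }\Sigma_\pm,\qquad i=0,1\text{ on }\Sigma_0 .
\]
Form $\Om_j$ from $E$ by adding the regions between sheets $1$ and $2$ over the caps, and removing the region between sheets $0$ and $1$ over the disc. The faces meet at positive angles, so for large $j$ the eight sheets meet only at points of the faces that lie in $K_j$. These points form an $\cH^n$-null set. Up to a null set, $\Ga_j$ is therefore the union of the sheets, with outer normal $(-1)^i\nu+O(1/j)$ on sheet $i$. The perimeters and diameters are bounded, and $\Om_j\to E$.

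It suffices to treat $p>1$. Let $X$ be admissible in the definition of $\de_p(\Om_j)$, and put $X_i=X\circ f_i$. Since $Df_i$ is within $O(1/j)$ of the identity, the $X_i$ are bounded in $W^{1,1}(\Sigma)$, uniformly in $j$ and $X$, and
\[
\La_{\Om_j}(X)=\sum_\Sigma\sum_i\int_\Sigma\big(\dv_\Sigma X_i-n(-1)^iX_i\cdot\nu\big)+O(1/j).
\]
If every $X_i$ is replaced by $X$, the sum vanishes by \eqref{eq:balance}. The differences $U_i=X_i-X$ vanish on $\Sigma\cap K_j$, and in particular on $S$. Integration by parts on each face gives
\[
|\La_{\Om_j}(X)|\le C\sum_\Sigma\sum_i\|U_i\|_{L^1(\Sigma)}+C/j .
\]
Take any sequence of admissible fields, one for each $j$. By Rellich's theorem, the corresponding $U_i$ are precompact in $L^1(\Sigma)$. They vanish on the level sets $\{jx_1\in\mathbb Z\}$. By the one-dimensional Poincar\'e inequality, they tend to zero in $L^1$ near every interior point of $\Sigma$ at which $x_1$ is a local coordinate. Almost every point is of this kind, so $\|U_i\|_{L^1(\Sigma)}\to0$. Thus $\de_p(\Om_j)\to0$.
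\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples} (ii)]
Write $x=(y,x_N)$. Fix a radial function $g\in C_c^\infty(\{|y|<1\})$ with $g\ge0$ and $g(0)>0$. Let $\Om_t$ be obtained from $B_1(e_N)\cup B_1(-e_N)$ by replacing the two boundary sheets near the origin by the graphs $x_N=\pm\psi(y)$, where
\[
\psi(y)=1-\sqrt{1-|y|^2}+t^2g(y/t).
\]
For $|y|\le t$ we have $\psi=O(t^2)$, $\na\psi=O(t)$ and $D^2\psi=O(1)$. The function $H-1$ vanishes outside the modified parts. On both of them it is the same bounded, even function of $y$. If $|X|+|DX|\le1$, then
\begin{align*}
\La_{\Om_t}(X)&=n\int_{|y|<t}(H-1)\big[X(y,\psi)\cdot(\na\psi,-1)+X(y,-\psi)\cdot(\na\psi,1)\big]\,dy\\
&=n\int_{|y|<t}(H-1)\big[2X(0)\cdot(\na\psi,0)+O(t^2)\big]\,dy=O(t^{n+2}),
\end{align*}
because $\na\psi$ is odd. So $\de_1(\Om_t)\le Ct^{N+1}$.

On the upper graph, for $|y|\le t$, we have $x-\nu=e_N-(t\na g(y/t),0)+O(t^2)$. At most one point of $Z$ lies in $B_1(e_N)$. Since $\na g$ is not constant, $w_Z\ge ct$ on a set of area at least $ct^n$, with $c>0$ independent of $Z$. The lower bound for $\|w_Z\|_{1,\infty}$ follows.
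\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:MS}}\label{app:MS}

We need a small monotone field that expands a given set and has a bounded derivative.

\begin{lem}\label{lem:field}
Let $S\subset\RR^n$ be compact, and let $\omega_ns^n>|S|$. There is a smooth $Y:\RR^n\to\RR^n$, with $DY$ symmetric, such that
\[
|Y|\le s\ \text{ and }\ 0\le DY\le I\ \text{ in }\RR^n,\qquad\dv Y\ge1/2\ \text{ on }S .
\]
\end{lem}

\begin{proof}
Choose a continuous $g>0$ such that $g\ge1$ on an open set $O\supset S$, $g(y)\le Ce^{-|y|}$, and $\int g\le\omega_ns^n$. Let $\mathcal K$ be the set of convex $s$-Lipschitz functions $v$ on $\RR^n$ with $v(0)=0$. It is convex, and compact under locally uniform convergence.

For $v\in\mathcal K$, put $g_v(x)=g(x+\na v(x))$. The resolvent $J_v=(\mathrm{id}+\partial v)^{-1}$ is a $1$-Lipschitz map defined on all of $\RR^n$, and $\{g_v>t\}\subset J_v(\{g>t\})$. Hence $\int g_v\le\int g$. By Brenier's theorem \cite[Theorem 2.12]{Vi}, there is a convex function $\mathcal Tv$ whose gradient pushes the probability density $g_v/\int g_v$ to the uniform probability on the ball of radius $s$. Since $g_v>0$, this function is finite, $s$-Lipschitz, and unique up to a constant. We normalize it so that $\mathcal Tv\in\mathcal K$.

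The map $\mathcal T$ is continuous. Indeed, if $v_i\to v$, then $\na v_i\to\na v$ a.e., and $g_{v_i}\to g_v$ in $L^1$ by dominated convergence. Along any convergent subsequence of $\mathcal Tv_i$ the gradients converge a.e. So the limit has the push-forward property that characterizes $\mathcal Tv$.

By Schauder's theorem, $\mathcal T$ has a fixed point $v$. By Alexandrov's second differentiability theorem and McCann's Jacobian equation \cite[Theorem 4.8]{Vi}, outside a null set $\mathcal N$ the map $\partial v$ is single-valued and differentiable, and
\begin{equation}\label{eq:MA}
\det D^2v(x)=\frac{\omega_ns^n}{\int g_v}\,g_v(x)\ge g(x+\na v(x)).
\end{equation}

Let $J=J_v$ and $Y_0=\mathrm{id}-J$. This is the gradient of the Moreau envelope $y\mapsto\min_x\{v(x)+|x-y|^2/2\}$. So $DY_0$ is symmetric and $0\le DY_0\le I$ almost everywhere. Also $Y_0(y)\in\partial v(J(y))$, so $|Y_0|\le s$.

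We claim that $\dv Y_0\ge1/2$ a.e.\ in $O$. If $\det DJ(y)=0$, then $DY_0(y)$ has the eigenvalue $1$. By the area formula, this covers a.e.\ $y\in J^{-1}(\mathcal N)$. If $y\in O$ and $x=J(y)\notin\mathcal N$, then $y=x+\na v(x)$ and $DJ(y)=(I+D^2v(x))^{-1}$. By \eqref{eq:MA}, $D^2v(x)$ has an eigenvalue at least $1$. So $DY_0(y)$ has an eigenvalue at least $1/2$, which proves the claim. Take for $Y$ a mollification of $Y_0$ at a scale smaller than $\dist(S,\RR^n\setminus O)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:MS}]
Let $K\subset\Ga\cap U$ be compact, and let $\omega_ns^n>\mu(U)$. For $1\le i\le N$, let $\pi_i$ be the orthogonal projection onto $e_i^\perp$. Since $\cH^n(\pi_iK)\le\mu(U)$, Lemma \ref{lem:field} gives a field $Y_i:e_i^\perp\to e_i^\perp$ for the set $\pi_iK$. The matrix $A_i=D(Y_i\circ\pi_i)$ is symmetric and nonnegative, and $A_ie_i=0$. Hence
\[
\dv_\Ga(Y_i\circ\pi_i)=\tr A_i-\nu\cdot A_i\nu\ge(1-|\pi_i\nu|^2)\tr A_i=\nu_i^2\tr A_i .
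\]
So $Y=\sum_iY_i\circ\pi_i$ satisfies $\dv_\Ga Y\ge0$ on $\Ga$ and $\dv_\Ga Y\ge1/2$ on $K$. Moreover $|Y|\le Ns$ and $|DY|\le C$. By \eqref{eq:beta},
\begin{align*}
\frac12\int_K\zeta\,d\mu\le\int\zeta\dv_\Ga Y\,d\mu&\le\La_{\Om,\la}(\zeta Y)+Cs\int(\zeta+|\na\zeta|)\,d\mu\\
&\le Cs\int(\zeta+|\na\zeta|)\,d(\mu+\beta)+C\int\zeta\,d\beta .
\end{align*}
Take the supremum over $K$ and the infimum over $s$.
\end{proof}

\section{Proof of Proposition \ref{prop:compact}}\label{app:compact}

\begin{proof}
Along a subsequence, $\Ga_j$ converges to a varifold $V$, and $\Om_j$ converges locally to a set $E$ with $\cH^n\res\partial^*E\le\|V\|$. Passing to the limit in \eqref{eq:beta} gives \eqref{eq:critical}. In particular, $V$ has locally bounded first variation.

\emph{Step 1: rectifiability.} Let $x$ lie in the support of $V$, and put $m(r)=\|V\|(\overline B_r(x))>0$. Pass to the limit in \eqref{eq:MS} with $U=B_r(x)$, and let $\zeta$ increase to $\chi_U$ through radial functions. For a.e.\ $r$ we obtain
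\[
m(r)\le Cm(r)^{1/n}\big(m(r)+m'(r)\big).
\]
As long as $Cm^{1/n}\le1/2$, this gives $(m^{1/n})'\ge c>0$. So $\liminf_{r\to0}r^{-n}m(r)>0$. By Allard's rectifiability theorem \cite[Theorem 42.4]{Si}, $V$ is rectifiable.

\emph{Step 2: blow-up.} At $\|V\|$-a.e.\ point $x_0$, the blow-ups of $V$ converge to a hyperplane with constant multiplicity $\theta\in(0,\infty)$. Choose coordinates $x=(y,x_N)$ in which it is $\{x_N=0\}$. Let $E'$ be any subsequential limit of the blow-ups of $E$ at $x_0$. Its boundary lies in the hyperplane, so $E'$ is $\emptyset$, $\RR^N$ or a half-space.

We show that $\theta$ is an integer, which is odd if and only if $E'$ is a half-space. This proves the proposition. Indeed, $E$ then has volume density $1/2$ at $x_0$ if $\theta$ is odd, and $x_0\notin\partial^*E$ if $\theta$ is even. By Federer's theorem, $\cH^n$-a.e.\ point of density $1/2$ lies in $\partial^*E$.

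By rescaling and a diagonal argument, we may assume that $\Ga_j$ converges to the hyperplane with multiplicity $\theta$, that $\Om_j\to E'$ locally, that $\la_j\to0$, and that $\beta_j\to0$ on compact sets. Write $\nu=(\nu',\nu_N)$. Varifold convergence gives $|\nu'|\mu_j\to0$ on compact sets. Take $\phi\in C_c^\infty((-2,2);[0,1])$ with $\phi=1$ on $[-1,1]$, and put
\[
\theta_j(y):=\sum_{t:\,(y,t)\in\Ga_j}\phi(t).
\]
By the area formula, $\theta_j\,dy$ is the projection of $\phi(x_N)|\nu_N|\mu_j$ to $\RR^n$. So $\theta_j\,dy\rightharpoonup\theta\,dy$.

\emph{Step 3: convergence in measure.} We use the argument of Allard's strong constancy lemma \cite{All86}. For $Y\in C_c^1(\RR^n;\RR^n)$ and $X=\phi(x_N)(Y(y),0)$,
\[
\dv_\Ga X=\phi\dv Y-\phi\,\nu'\cdot DY\nu'-\phi'\nu_N\,Y\cdot\nu',\qquad X\cdot\nu=\phi\,Y\cdot\nu' .
\]
Since $1-|\nu_N|\le|\nu'|$, inequality \eqref{eq:beta} gives
\[
\Big|\int\theta_j\dv Y\,dy\Big|\le\int(|Y|+|DY|)\,d\fm_j ,
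\]
where $\fm_j$ is the projection of $C(\beta_j+|\nu'|\mu_j)\res\{|x_N|\le2\}$. Thus $\fm_j\to0$ on compact sets.

Let $u_j=\psi(\theta_j-\theta)$, where $\psi\in C_c^\infty(\RR^n)$ equals $1$ on the unit ball. By Hahn--Banach and the product rule, $\na u_j=f_j+\dv F_j$ for measures $f_j,F_j$ supported in a fixed compact set. Here $f_j$ is bounded and tends weakly to zero, and $|F_j|(\RR^n)\to0$. After a mollification that changes $u_j$ by $o(1)$ in $L^1$, we may take all these objects smooth. With $k(y)=y/(n\omega_n|y|^n)$, the gradient of the fundamental solution,
\[
u_j=k*f_j+k*\dv F_j .
\]
The first term tends to zero in $L^1_{\rm loc}$, as one sees by approximating $k$ in $L^1_{\rm loc}$ by continuous kernels. The second tends to zero in measure, by the weak $(1,1)$ estimate for second derivatives of the Newtonian potential. Hence $\theta_j\to\theta$ in measure on the unit ball.

\emph{Step 4: counting.} We have $\mu_j(\{|y|\le1,\ 1\le|x_N|\le3\})\to0$ and $\Om_j\to E'$ locally. By (F4), for all $y$ in the unit ball outside a set of measure $o(1)$, the vertical line through $y$ does not meet $\Ga_j$ in $\{1\le|x_N|\le3\}$, and $\chi_{\Om_j}=\chi_{E'}$ a.e.\ on that part of the line. For such $y$, $\theta_j(y)$ is the number of jumps of $\chi_{\Om_j}(y,\cdot)$ in $(-1,1)$. This is an integer, and it is odd exactly when $E'$ is a half-space. By Step 3, the same is true of $\theta$.
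\end{proof}

\end{document}
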